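\documentclass{amsart}
\usepackage{amsthm,amssymb,amsmath,enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\eps}{\varepsilon}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\one}{\mathbf{1}}

\title{Large rainbow matchings in hypergraphs: the constant is four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Aharoni, Berger, Chudnovsky and Zerbib showed that $n$ matchings of size $n$ in an $r$-uniform hypergraph have a rainbow matching of size about $n/(r-\frac12)$, and this was later raised to about $2n/(r+1)$. We prove that the true value is $(4+o(1))n/r$, where $r\to\infty$ and $n$ is large in terms of $r$. The same holds for $r$-partite hypergraphs. In a range of smaller $n$, which extends beyond all powers of $r$, the true value is $(1+o(1))n/r$. Both upper bounds come from a construction of superpolynomially many pairwise cross-intersecting matchings of size $(1-o(1))r$.
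\end{abstract}

\maketitle

\section{Introduction}

Let $(F_1,\ldots,F_n)$ be a family of matchings in a hypergraph, with repetitions allowed. A matching is {\em rainbow} if its edges can be assigned distinct indices $i$ so that each edge belongs to the corresponding $F_i$. As in \cite{abcz}, the notation $(a,b)\to_r c$ means that any $a$ matchings of size $b$ in an $r$-uniform hypergraph have a rainbow matching of size at least $c$, and $(a,b)\to_r^P c$ is the same statement for $r$-partite hypergraphs. Logarithms are natural.

The Aharoni--Berger conjecture \cite{ab,abcz} states that $(n,n)\to_2 n-1$. For hypergraphs, Aharoni, Berger, Chudnovsky and Zerbib \cite{abcz} asked whether the loss is bounded by a function of $r$. Bowtell, Freschi, Kronenberg and Yan showed that it is not, and proposed the following instead.

\begin{conjecture}[\cite{bfky}]\label{conj}
$(n,n)\to_r n-o(n)$ for every fixed $r$.
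\end{conjecture}

The bounds in the literature are these:

\begin{enumerate}[ (F1)]
\item $(n,n)\to_2^P n-\sqrt n$ \cite{bgs}, and $(n,n)\to_2 n-20n^{7/8}$ for large $n$ \cite{cps}.
\item $(n,n)\to_r n/r$, by a greedy choice.
\item $(n,n)\to_3^P n/2$ \cite{ach}.
\item $(n,n)\to_r \big(n-\frac12-\frac{3}{4r-6}\big)/\big(r-\frac12\big)$ \cite{abcz}.
\item $(n,n)\to_r \big(2n-\binom{2r}{r}\big)/(r+1)$ for $r\ge3$ \cite{bfky}.
\item For $r\ge 3$ and $n>6^r$, if $(n,n)\to_r^P c$ then $c\le n-\frac1{12r}n^{1-1/r}$ \cite{bfky}.
\end{enumerate}

So for large $n$ they leave a gap between $2n/(r+1)$ and $n-o(n)$. We close this gap asymptotically in $r$.

\begin{theorem}\label{main}
For every $\eps>0$ there is a constant $C$ such that the following hold for all $r\ge C$.
\begin{enumerate}
\item If $n\ge C^r$, then $(n,n)\to_r (4-\eps)\frac nr$.
\item If $n\ge r^C$, then $(n,n)\not\to_r^P (4+\eps)\frac nr$.
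\item If $Cr\le n\le \exp\big(r^{1/(5\log\log r)}\big)$, then $(n,n)\not\to_r^P (1+\eps)\frac nr$.
\end{enumerate}
\end{theorem}

For large $r$, Part (1) gains a factor of almost $4$ over (F4) and almost $2$ over (F5). By Part (2) it is best possible, and in particular Conjecture \ref{conj} fails for large $r$. Part (3) shows that the lower bound on $n$ in Part (1) cannot be made polynomial in $r$, and that (F4) is asymptotically sharp in the stated range. The constant $C$ is large, and the theorem says nothing about small $r$. The proof is in Section \ref{sec:main}.
\medskip

The constructions are built from cross-intersecting matchings.

\begin{definition}
Two matchings are {\em cross-intersecting} if each edge of the first meets each edge of the second.
\end{definition}

In an $r$-uniform hypergraph, two nonempty cross-intersecting matchings have size at most $r$. Pairwise cross-intersecting matchings of size exactly $r$ correspond to orthogonal Latin squares, so there are at most $r+1$ of them. This is the fact behind (F4). Our second theorem says that slightly smaller matchings behave quite differently.

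\begin{theorem}\label{cross}
For all large $r$ there is an $r$-partite $r$-uniform hypergraph containing at least $\exp\big(r^{1/(5\log\log r)}\big)$ pairwise cross-intersecting matchings, all of the same size $d=(1-o(1))r$.
\end{theorem}

The construction, given in Section \ref{sec:cross}, is explicit. Its matchings are perfect, so it yields covering arrays of strength two with $d$ symbols, $(1+o(1))d^2$ rows and superpolynomially many columns. For comparison, the usual product construction (see \cite{colbourn}) uses about $bd^2$ rows for $d^b$ columns.

\begin{remark}
Replacing the vertices of a sparse structure by systems of cross-intersecting matchings, as in Part (2), is an idea from hardness proofs for set packing \cite{hss,lst}. The constant $4$ arises in a similar way in the work of Lee and Manurangsi \cite{lm} on independent sets in claw-free graphs. The proof of Part (1) is a version of the R\"odl nibble \cite{rodl}. In it, the rate at which an edge is offered is divided by the probability that the edge is still available, a device familiar from online edge coloring \cite{klsst}.
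\end{remark}

\section{Proof of Theorem \ref{main}}\label{sec:main}

We first describe the idea of Part (1). The neighborhood of each edge is split into parts that hardly interact. In a random greedy process an edge then remains available with probability bounded away from zero, provided that in each part the expected number of chosen edges is bounded away from $1$. One part of each chosen edge, its center, can be disregarded: many disjoint edges with essentially the same center are chosen together, and they share the cost of keeping it clear. Giving every edge two possible centers leads to the constant $4$.

\subsection{Definitions and lemmas}
Let $F_1,\ldots,F_n$ be matchings of size $n$ in an $r$-uniform hypergraph, and let $\Omega=\{(i,f)\mid f\in F_i\}$. The {\em color} of the element $(i,f)$ is $i$. For distinct $x,y\in\Omega$ write $x\sim y$ if their edges meet, and let $N(x)=\{y\mid y\sim x\}$. We regard a rainbow matching as a set of pairwise non-adjacent elements of distinct colors.

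Give $\Omega$ the measure $\mu(A)=|A|/(rn)$. All integrals are with respect to $\mu$. Since $N(x)$ has at most $r$ elements of each color,
$$\mu(N(x))\le1,\qquad\text{while}\qquad V:=\mu(\Omega)=\frac nr .$$

\begin{definition}
A {\em $\kappa$-kernel} is a symmetric function $K:\Omega^2\to[0,\kappa]$ with $\int K(x,y)\,dy\le\kappa$ for all $x$. It acts on functions by $Kf(x)=\int K(x,y)f(y)\,dy$. For $A,B\subseteq\Omega$ we write $K[A,B]=\int_A\int_BK$.
\end{definition}

Let $P$ be the indicator function of $\sim$. Then $P$ is a $1$-kernel, and so is each operator power $P^j$, $j\ge1$.

\begin{lemma}\label{parts}
For all $\kappa\ge1$ and $\delta,\zeta\in(0,1)$ there is $M$ with the following property. If $K$ is a $\kappa$-kernel and $1/(rn)\le\zeta$, then there are sets $Z(g)\subseteq\Omega$, $g\in\Omega$, of measure at most $M$, such that every $N(x)$ has a partition into at most $1+1/\zeta$ parts satisfying:
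\begin{enumerate}
\item $\sum_{A\ne A'}K[A,A']\le\delta$, where the sum is over ordered pairs of parts.
\item If $A$ is a part with $\mu(A)\ge2\zeta$, then $\mu(A\setminus Z(g))\le\zeta$ for every $g\in A$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\eta=\delta^2\zeta^2/(4\kappa)$ and $\ell=\lceil\kappa/\eta\rceil+1$. For $g\in\Omega$ define
$$Z_1=\{y\mid K(g,y)\ge\eta\},\qquad Z_{j+1}=Z_j\cup\{y\mid K\one_{Z_j}(y)\ge\eta\},$$
and let $Z(g)=Z_\ell$. By Markov's inequality $\mu(Z(g))\le M:=(1+\kappa/\eta)^\ell$.

Start with $N(x)$ as a single part. As long as some part can be split into sets $X,Y$ with $K[X,Y]<\delta\mu(X)\mu(Y)$, split it. Two elements are separated at most once, so (1) holds at the end. Now merge the parts of measure less than $\zeta$ into groups of measure less than $2\zeta$, so that at most one group has measure less than $\zeta$. This preserves (1) and leaves at most $1+1/\zeta$ parts.

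A part $A$ with $\mu(A)\ge2\zeta$ was not formed by merging. Hence
\begin{equation}\label{expand}
K[X,A\setminus X]\ge\delta\mu(X)\mu(A\setminus X)\qquad\text{for all }X\subseteq A.
\end{equation}
Let $g\in A$ and $X_j=A\cap Z_j$. Taking $X=\{g\}$ gives $\delta\zeta\le\int_AK(g,y)\,dy\le\eta+\kappa\mu(X_1)$, so $\mu(X_1)\ge\delta\zeta/(2\kappa)$. If $\mu(A\setminus X_j)>\zeta$, then \eqref{expand} gives
$$2\eta\le K[X_j,A\setminus X_j]\le\eta+\kappa\mu(X_{j+1}\setminus X_j),$$
so $\mu(X_{j+1})\ge\mu(X_j)+\eta/\kappa$. Since $\mu(A)\le1$, this cannot happen for all $j\le\ell$, and (2) follows.
\end{proof}

The next lemma is the only place where $n$ has to be large in terms of $r$. Its first step is a color-coding argument \cite{ayz}; see \cite{psz} for sharper bounds of this type.

\begin{lemma}\label{bundles}
Let $S$ be a positive integer, $r\ge S^2$ and $n\ge S^{Sr+2}$. Then for every $g\in\Omega$ the set $N(g)$ can be partitioned into at most $3rn/S$ rainbow matchings.
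\end{lemma}
\begin{proof}
Any $S^{Sr+1}$ matchings of size $S$ have a rainbow matching of size $S$. Indeed, number the edges of each matching, and give the vertices independent uniform labels from $\{1,\ldots,S\}$. With probability $S^{-Sr}$, a given matching has all vertices of its $j$th edge labeled $j$, for every $j$. So for some labeling there are $S$ such matchings, and we take the $j$th edge from the $j$th of them.

Remove rainbow matchings of size $S$ from $N(g)$ for as long as possible. There are at most $rn/S$ of these. At the end fewer than $S^{Sr+1}$ colors have $S$ or more elements left. Thus at most $Sn+rS^{Sr+1}\le2rn/S$ elements remain, and we take them as singletons.
\end{proof}

Suppose now that every $N(x)$ is partitioned into at least two parts, where empty parts are allowed.

\begin{definition}
A {\em choice of centers} designates, for every $x$, two parts of $N(x)$ as the {\em centers} of $x$. Given such a choice:
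\begin{enumerate}
\item A {\em role} of $x$ is a pair $\varphi=(x,A_\varphi)$, where $A_\varphi$ is a center of $x$.
\item For $y\sim x$, let $w(x,y)=\frac12$ if $y$ lies in a center of $x$, and $w(x,y)=1$ otherwise. This is the proportion of the roles $\varphi$ of $x$ with $y\notin A_\varphi$.
\item The {\em load} of a part $A$ of $N(x)$ is $D(x,A)=\int_Aw(y,x)\,dy$.
\item For a role $\varphi$ of $x$, let $D_\varphi$ be the largest load of a part of $N(x)$ other than $A_\varphi$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{quarter}
For some choice of centers, the average of $D_\varphi$ over the $2n^2$ roles is at most $\frac14$.
\end{lemma}
\begin{proof}
Choose the centers so as to minimize the sum of $w(x,y)w(y,x)$ over adjacent pairs $\{x,y\}$. Let $A_1(x),A_2(x)$ be the centers of $x$. The terms involving $x$ add up to
$$rn\Big(\sum_AD(x,A)-\tfrac12D(x,A_1(x))-\tfrac12D(x,A_2(x))\Big),$$
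and the loads $D(x,A)$ do not depend on the centers of $x$. By minimality, the centers of $x$ are two parts of largest load. So for each role $\varphi$ of $x$, the number $D_\varphi$ is the load of the other center.

Let $b(x,y)=1$ if $y$ lies in a center of $x$, and $b(x,y)=0$ otherwise. Symmetrizing in $x$ and $y$, we get
\begin{align*}
\int\big(D(x,A_1(x))+D(x,A_2(x))\big)\,dx
&=\iint_{x\sim y}b(x,y)\big(1-\tfrac12b(y,x)\big)\\
&=\frac12\iint_{x\sim y}\big(b(x,y)+b(y,x)-b(x,y)b(y,x)\big).
\end{align*}
The last integrand is at most $1$, so the right-hand side is at most $V/2$. The left-hand side is $2V$ times the average of $D_\varphi$.
\end{proof}

\subsection{A random process}
Fix $0<\eps<\frac1{10}$. We shall find a rainbow matching of size at least $(4-26\eps)V$, which suffices for Part (1). Put
$$p=\tfrac12\eps^{1/\eps},\qquad \Lambda=\frac1{\eps p},\qquad k=\Big\lceil\frac{\Lambda^2}{\eps}\Big\rceil,\qquad \Delta=\frac1{\eps k},$$
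$$\kappa=e^{2\Lambda},\qquad \delta=\frac p{2\Lambda},\qquad \zeta=\frac{\eps}{2\Lambda^2},\qquad a=3+\frac1\zeta.$$
Let $M$ be given by Lemma \ref{parts}. Let $\Sigma$ be a set of $\lceil8a^2\Lambda\kappa/(\zeta\eps^2p)\rceil$ powers of $2$, each at least $3\Lambda M/\eps$, and let $S=\lceil\Lambda\max\Sigma/\zeta\rceil$. All these depend only on $\eps$. We assume $r\ge\max(S^2,k)$ and $n\ge S^{Sr+2}$, which is the case if $C$ is large enough.

Let
$$H=\Big(I+\frac\Lambda kP\Big)^k,\qquad K=H^2-I.$$
Then $K$ is a nonnegative combination of $P,P^2,\ldots,P^{2k}$ with coefficient sum at most $\kappa$, so it is a $\kappa$-kernel. Apply Lemma \ref{parts} to $K$ and add two empty parts to each partition, so that each $N(x)$ has at most $a$ parts. Call a part {\em large} if its measure is at least $2\zeta$. Choose centers by Lemma \ref{quarter}. For each $g\in\Omega$ fix a partition of $N(g)$ as in Lemma \ref{bundles}, and call its members the {\em bundles} of $g$.

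One parameter remains to be chosen. Let $\omega=S/(rn)^2$ and $h_x=H\one_{N(x)}$. For $x\in\Omega$ and $s\in\Sigma$ define
$$\theta_x(B)=\frac{\Lambda}{\zeta S}\sum_{y\in B}h_x(y),\qquad
e_s(x)=a^2\sum_{(g,B)}\frac\omega s\min\big(1,s^2\theta_x(B)^2\big),$$
where $(g,B)$ ranges over all pairs in which $B$ is a bundle of $g$.

\begin{claim}\label{scale}
There is $s\in\Sigma$ such that $e_s(x)\le p/2$ for all but at most $\eps^2|\Omega|$ elements $x$.
\end{claim}
\noindent{\em Proof of the claim.}
For every $\theta\ge0$ we have $\sum_{s\in\Sigma}\min(1/s,s\theta^2)\le4\theta$, by summing two geometric series. Also
$$\sum_{(g,B)}\omega\theta_x(B)=\frac\Lambda\zeta\int Ph_x\le\frac{\Lambda\kappa}\zeta .$$
Hence $\sum_{s\in\Sigma}e_s(x)\le4a^2\Lambda\kappa/\zeta$ for every $x$. So for some $s\in\Sigma$ the average of $e_s(x)$ over $x$ is at most $\eps^2p/2$, and Markov's inequality applies.
\hfill$\diamondsuit$
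\medskip

Fix such an $s$, and call $x$ and its roles {\em good} if $e_s(x)\le p/2$.

A role $\varphi$ of $x$ and a role $\psi$ of $y$ {\em clash} if $x\sim y$, $y\notin A_\varphi$ and $x\notin A_\psi$. The process has rounds $m=1,\ldots,k$, in each of which some roles are {\em offered} at random. A role is {\em free} in round $m$ if no role clashing with it was accepted in an earlier round. An offer is {\em accepted} if its role is free. Let $p_{\varphi,m}$ be the unconditional probability that $\varphi$ is free in round $m$, and put
$$T_\varphi=\frac{1-\eps}{D_\varphi+\eps},\qquad
\rho_{\varphi,m}=\begin{cases}1/\max(p_{\varphi,m},p)&\text{if }m\Delta\le T_\varphi,\\ 0&\text{otherwise.}\end{cases}$$
These are deterministic numbers, defined once the distribution of the earlier rounds is known. The offers of round $m$ are made as follows, all random choices being independent of each other and of the earlier rounds.

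\begin{itemize}
\item Each pair $(g,B)$ is {\em activated} a Poisson number of times, with mean $\omega/(sk)$. At each activation, every role $\varphi$ of an element of $B$ for which $A_\varphi$ is large and contains $g$ is offered with probability
\begin{equation}\label{prob}
\frac{s\rho_{\varphi,m}}{2\eps S\mu(A_\varphi)}\le\frac{s\Lambda}{\zeta S}\le1 .
\end{equation}
The roles offered at one activation form a {\em packet} with {\em anchor} $g$.
\item Each role $\varphi$ for which $A_\varphi$ is not large is offered a Poisson number of times, with mean $\Delta\rho_{\varphi,m}/(2rn)$. Each such offer is a packet by itself, with no anchor.
\end{itemize}

Since the two centers of an element are disjoint, a packet has at most one role of each element. The elements of a packet form a rainbow matching.

Suppose $\varphi$ is a role of $x$ and $A_\varphi$ is large. Each of the $rn\mu(A_\varphi)$ elements $g\in A_\varphi$ has exactly one bundle containing $x$. It follows that in this case too the expected number of offers of $\varphi$ in round $m$ is $\Delta\rho_{\varphi,m}/(2rn)$. Therefore:

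\begin{enumerate}[ (P1)]
\item For every $X\subseteq\Omega$, the expected number of offers of roles of elements of $X$ in one round is at most $\frac\Lambda k\mu(X)$.
\item The expected number of accepted offers of $\varphi$ in round $m$ is at most $\Delta/(2rn)$, with equality if $m\Delta\le T_\varphi$ and $p_{\varphi,m}\ge p$.
\end{enumerate}

The {\em type} of a packet consists of its round, its anchor (if any) and its set of roles. Let $\xi_\beta$ be the number of packets of type $\beta$. By the splitting property of the Poisson distribution, the $\xi_\beta$ are independent Poisson variables. Denote their means by $\nu(\beta)$. We write $y\in\beta$ if $\beta$ includes a role of $y$.

\subsection{Part (1) of Theorem \ref{main}}
The main step is the following.

\begin{lemma}\label{free}
If $\varphi$ is good and $m\Delta\le T_\varphi$, then $p_{\varphi,m}\ge p$.
\end{lemma}
\begin{proof}
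Let $\varphi$ be a role of $x$. Throughout the proof, $A$ and $A'$ range over the parts of $N(x)$ other than $A_\varphi$. Let $E_A$ be the event that no role $\psi$ of an element of $A$ with $x\notin A_\psi$ is accepted before round $m$. Then $p_{\varphi,m}=\Pr(\bigcap_AE_A)$.

By (P2), $E_A$ fails with probability at most $L_A:=T_\varphi D(x,A)$. We have $L_A\le1-\eps$ and $\sum_AL_A\le T_\varphi\le(1-\eps)/\eps$. By concavity of the logarithm, $1-L\ge\eps^{L/(1-\eps)}$ for $0\le L\le1-\eps$. Hence
\begin{equation}\label{product}
\prod_A\Pr(E_A)\ge\eps^{1/\eps}=2p .
\end{equation}
It remains to show that the events $E_A$ are nearly independent.

Define the {\em exploration} of $A$ as follows. Start with $X=A$, and go through the rounds $m-1,m-2,\ldots,1$ in this order. In each round, {\em inspect} $\xi_\beta$ for all types $\beta$ of that round that contain an element of $X$. Then, for every $y$ in the current set $X$ that has a role offered in this round, add $N(y)$ to $X$, and pass to the preceding round. Whether an offer of a role of $y$ is accepted depends only on the earlier accepted offers in $N(y)$. So the inspected values determine whether $E_A$ holds.

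Let $q(y)$ be the probability that $y\in X$ when the exploration reaches a given round. At that point $X$ is independent of the offers of this round. By (P1), processing the round therefore replaces $q$ by a function that is at most $(I+\frac\Lambda kP)q$. So at all times $q\le h_A:=H\one_A$. Consequently the probability $q_A(\beta)$ that $\xi_\beta$ is inspected satisfies
\begin{equation}\label{inspect}
q_A(\beta)\le\min\Big(1,\sum_{y\in\beta}h_A(y)\Big).
\end{equation}

Take independent copies $\xi^A$ of the vector $(\xi_\beta)$, one for each $A$, and a further copy $\xi^0$. Run the explorations one after another, that of $A$ on $\xi^A$. Let $\tilde\xi_\beta=\xi^A_\beta$ for the first $A$ whose exploration inspects $\beta$, and let $\tilde\xi_\beta=\xi^0_\beta$ if there is none. Each coordinate of $\tilde\xi$ is copied from a variable that is independent of everything seen up to that moment. So $\tilde\xi$ has the same distribution as $\xi$.

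Say that a {\em collision} occurs if, for some $A\ne A'$, some $\beta$ with $\xi^A_\beta>0$ is inspected by the explorations of both $A$ and $A'$. If there is no collision, then for every $A$ the vectors $\tilde\xi$ and $\xi^A$ agree on all coordinates inspected by the exploration of $A$. In that case $E_A$ holds for $\tilde\xi$ if and only if it holds for $\xi^A$. Thus
\begin{equation}\label{couple}
p_{\varphi,m}\ge\prod_A\Pr(E_A)-\Pr(\text{collision}).
\end{equation}

Whether $\beta$ is inspected depends only on rounds later than that of $\beta$. Hence
$$\Pr(\text{collision})\le\sum_{A\ne A'}\sum_\beta\nu(\beta)q_A(\beta)q_{A'}(\beta).$$
By \eqref{inspect}, and since $h_A,h_{A'}\le h_x$,
\begin{equation}\label{twoterms}
q_A(\beta)q_{A'}(\beta)\le\sum_{y\in\beta}h_A(y)h_{A'}(y)+\min\Big(1,\sum_{y,y'\in\beta,\ y\ne y'}h_x(y)h_x(y')\Big).
\end{equation}
By (P1), the first term of \eqref{twoterms} contributes in total at most
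$$\Lambda\sum_{A\ne A'}\int h_Ah_{A'}=\Lambda\sum_{A\ne A'}K[A,A']\le\Lambda\delta=\frac p2 .$$
Here we used that $H$ is self-adjoint and that $A\cap A'=\emptyset$.

The second term vanishes for packets with no anchor. For the packet produced by an activation of $(g,B)$, its expectation is at most $\min(1,s^2\theta_x(B)^2)$, because the roles are offered independently with probabilities bounded as in \eqref{prob}. The expected number of activations of $(g,B)$ over all rounds is $\omega/s$, and there are at most $a^2$ pairs $(A,A')$. So the second term contributes at most $e_s(x)\le p/2$.

Thus a collision has probability at most $p$, and the lemma follows from \eqref{product} and \eqref{couple}.
\end{proof}

We now count the accepted offers. Note that $T_\varphi\le1/\eps=k\Delta$ and $\Delta\le\eps$. By Lemma \ref{free} and (P2), a good role $\varphi$ has in expectation at least $(T_\varphi-\eps)/(2rn)$ accepted offers. By Lemma \ref{quarter} and convexity, the average of $T_\varphi$ over all roles is at least
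$$\frac{1-\eps}{\frac14+\eps}\ge4-20\eps .$$
By Claim \ref{scale}, the roles that are not good contribute at most $\eps$ to this average. Since there are $2n^2$ roles, the expected number of accepted offers is at least $(4-22\eps)V$.

It remains to turn them into a rainbow matching. Consider an offer of a role $\varphi$ of $x$. Let $Y=A_\varphi\setminus Z(g)$ if its packet has anchor $g$, and $Y=A_\varphi$ if its packet has no anchor. In both cases $\mu(Y)\le2\zeta$, in the first by Lemma \ref{parts}(2). {\em Discard} the offer if some other packet
\begin{enumerate}[ (a)]
\item contains an element of the same color as $x$, or
\item belongs to the same round and contains an element of $N(x)$, or
\item contains an element of $Y$, or
\item has an anchor $g'$ with $x\in Z(g')$.
\end{enumerate}

\begin{claim}\label{discard}
The expected number of discarded offers is at most $4\eps V$.
\end{claim}
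\noindent{\em Proof of the claim.}
The expected number of ordered pairs of distinct packets with types $\beta,\beta'$ is $\nu(\beta)\nu(\beta')$, also when $\beta=\beta'$. By (P1) the expected total number of offers is at most $\Lambda V$. A color class has measure $1/r$. So by (P1) again, rules (a), (b) and (c) discard in expectation at most
$$\Lambda V\cdot\frac\Lambda r,\qquad \Lambda V\cdot\frac\Lambda k,\qquad \Lambda V\cdot2\zeta\Lambda$$
offers, respectively. The expected number of packets with an anchor is at most $n^2\cdot\frac{3rn}S\cdot\frac\omega s=3V/s$, so rule (d) discards in expectation at most $\frac{3V}s\cdot\Lambda M$ offers. Each of these four bounds is at most $\eps V$.
\hfill$\diamondsuit$

\begin{claim}\label{rainbow}
The accepted offers that are not discarded have distinct elements, and these form a rainbow matching.
\end{claim}
\noindent{\em Proof of the claim.}
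Consider two such offers, of a role $\varphi$ of $x$ and a role $\psi$ of $y$. We may assume that they lie in different packets. By (a), $x$ and $y$ have different colors. Suppose $x\sim y$. By (b) the offers belong to different rounds, and since both were accepted, $\varphi$ and $\psi$ do not clash. So by symmetry we may assume $y\in A_\varphi$. By (c), the packet of the first offer has an anchor $g$, and $y\in Z(g)$. But then the second offer was discarded by (d), a contradiction.
\hfill$\diamondsuit$
\medskip

By Claims \ref{discard} and \ref{rainbow}, the process yields a rainbow matching of expected size at least $(4-26\eps)n/r$. Part (1) follows.

\subsection{Parts (2) and (3) of Theorem \ref{main}}
These parts use Theorem \ref{cross}, and the notation of the preceding subsections is no longer in force. We may assume $\eps<1$.

For Part (3), take $n$ of the matchings given by Theorem \ref{cross}, say $M_1,\ldots,M_n$. Take $\lceil n/d\rceil$ disjoint copies of the hypergraph, and let $F_i$ consist of $n$ edges from the union of the copies of $M_i$. A rainbow matching has at most one edge in each copy. So its size is at most $\lceil n/d\rceil$, which is less than $(1+\eps)n/r$ if $C$ is large.

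For Part (2) we place the copies on the vertices of a locally sparse graph.

\begin{lemma}\label{sparse}
Let $d,m$ be positive integers, $0<\eta<1$ and $\gamma=(200d^2)^{-1/\eta}$. There is a bipartite multigraph $\Gamma$ with sides of size $m$, which is the union of $d$ perfect matchings, in which every set $U$ of at most $\gamma m$ vertices spans at most $(1+\eta)|U|$ edges.
\end{lemma}
\begin{proof}
Choose the $d$ matchings independently and uniformly. Let $1\le u\le\gamma m$ and $j=\lceil(1+\eta)u\rceil\le2u$. The probability that some $u$ vertices span at least $j$ edges is at most
$$\binom{2m}u\binom{du}j\Big(\frac um\Big)^j\le\Big(\frac{2em}u\Big)^u(ed)^{2u}\Big(\frac um\Big)^{(1+\eta)u}\le(2e^3d^2\gamma^\eta)^u<4^{-u}.$$
The sum of these bounds is less than $1$.
\end{proof}

Apply Theorem \ref{cross} with $\lfloor r/2\rfloor$ in place of $r$. We obtain a hypergraph $Q$ with pairwise cross-intersecting matchings $M_1,M_2,\ldots$ of size $d=(\frac12-o(1))r$. Let $\eta=\eps/8$ and $m=\lceil n/d\rceil$, and let $\gamma$ and $\Gamma$ be as in Lemma \ref{sparse}. Put $k=\lceil4d/\gamma\rceil$. This is bounded by a power of $r$ depending only on $\eps$. So if $C$ is large, there are at least $k$ matchings $M_i$, and $n\ge k$.

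Take disjoint copies $Q_v$ of $Q$, one for each vertex $v$ of $\Gamma$. For $i\le k$ define a matching $G_i$ as follows. For every edge $uv$ in the $j$th perfect matching of $\Gamma$, include in $G_i$ the union of the copies in $Q_u$ and in $Q_v$ of the $j$th edge of $M_i$. If $r$ is odd, add a new vertex to each such union. Then $G_i$ is a matching of size $md\ge n$. Since $\Gamma$ is bipartite, the hypergraph $\bigcup_iG_i$ is $r$-partite and $r$-uniform. Shrink each $G_i$ to size $n$, and form a family of $n$ matchings in which each $G_i$ appears at most $\lceil n/k\rceil$ times.

Let $R$ be a rainbow matching. The edges of $R$ that represent copies of $G_i$ correspond to a set $R_i$ of edges of $\Gamma$. Let $U_i$ be the set of vertices covered by $R_i$. Since the $M_i$ are pairwise cross-intersecting, the sets $U_i$ are disjoint. Moreover,
$$|U_i|\le2\lceil n/k\rceil\le4n/k\le\gamma m ,$$
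so $|R_i|\le(1+\eta)|U_i|$. Hence
$$|R|\le(1+\eta)\sum_i|U_i|\le2(1+\eta)\lceil n/d\rceil<(4+\eps)\frac nr$$
if $C$ is large. This gives Part (2), and with it Theorem \ref{main}.
\medskip

Our argument finds a rainbow matching that uses only a small proportion of the colors, and it does not locate the passage from the constant $1$ to the constant $4$.

\begin{question}
Is it true that $(n,(\frac14+\eps)rn)\to_r n$ for every $\eps>0$, when $r$ is large and $n$ is large in terms of $r$? Does Part (3) of Theorem \ref{main} extend to all $n\ge Cr$ with $\log n=o(r)$?
\end{question}

\section{Proof of Theorem \ref{cross}}\label{sec:cross}

Call a family $\mathcal L$ of linear maps from $X$ to $G$ {\em covering} if $\{Lz\mid L\in\mathcal L\}=G$ for every nonzero $z\in X$. Such a family has at least $|G|$ members. The next lemma shows that slightly more suffice, even when the dimension of $X$ is exponential in that of $G$.

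\begin{lemma}\label{doubling}
For every prime $p$ and every $t\ge1$ there is a covering family of at most $(p+3)^t$ linear maps from $\FF_p^{2^{t-1}}$ to $\FF_p^t$.
\end{lemma}
\begin{proof}
For $t=1$ take all $p$ linear maps. Suppose $\mathcal L$ is a covering family of maps from $X$ to $\FF_p\times\FF_p^{t-1}$, and write each member as a pair $(\ell,L)$. It suffices to construct a covering family of at most $(p+3)|\mathcal L|$ maps from $X^2$ to $\FF_p^2\times\FF_p^{t-1}$.

Choose one nonzero vector $a=(a_1,a_2)$ on each of the $p+1$ lines through the origin of $\FF_p^2$. For every $(\ell,L)\in\mathcal L$ take the $p+1$ maps
\begin{equation}\label{first}
(z_1,z_2)\mapsto\big(\ell(a_1z_1+a_2z_2)\,a,\ L(a_1z_1+a_2z_2)\big)
\end{equation}
and the two maps
\begin{equation}\label{second}
(z_1,z_2)\mapsto\big((\ell(z_2),-\ell(z_1)),\ Lz_i\big),\qquad i=1,2 .
\end{equation}
Let $(z_1,z_2)\ne0$. Any target vector can be written as $(\lambda a,g)$, with $a$ one of the chosen vectors, $\lambda\in\FF_p$ and $g\in\FF_p^{t-1}$.
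\medskip

{\bf Case 1}: $u:=a_1z_1+a_2z_2\ne0$. Choose $(\ell,L)$ with $\ell(u)=\lambda$ and $Lu=g$. Then \eqref{first} sends $(z_1,z_2)$ to the target.
\medskip

{\bf Case 2}: $a_1z_1+a_2z_2=0$. Then $(z_1,z_2)=(-a_2z,a_1z)$ for some $z\ne0$, and for some $i$ we have $z_i=cz$ with $c\ne0$. Choose $(\ell,L)$ with $\ell(z)=\lambda$ and $Lz=c^{-1}g$. Then $(\ell(z_2),-\ell(z_1))=\lambda a$ and $Lz_i=g$, so \eqref{second} sends $(z_1,z_2)$ to the target.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cross}]
Let $t=\lfloor\log r/(3\log\log r)\rfloor$, so that $r^{1/t}\ge\log^3r\ge t^3$. Let $p$ be the largest prime not exceeding $r^{1/t}-3$. Then $(p+3)^t\le r$. By a theorem of Baker, Harman and Pintz \cite{bhp}, the interval $[u-u^{0.525},u]$ contains a prime for all large $u$. Hence $p\ge r^{1/t}(1-2t^{-1.425})$ for large $r$, and so $d:=p^t=(1-o(1))r$.

Let $X=\FF_p^{2^{t-1}}$ and $G=\FF_p^t$. Since $\frac13\log2>\frac15$, for large $r$ we have
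$$\log|X|\ge2^{t-1}\ge\tfrac14r^{\log2/(3\log\log r)}\ge r^{1/(5\log\log r)} .$$
By Lemma \ref{doubling}, repeating maps if necessary, there is a covering family $L_1,\ldots,L_r$ from $X$ to $G$. On the vertex set $\{1,\ldots,r\}\times G$ define the edges
$$f(x,g)=\{(j,g+L_jx)\mid1\le j\le r\},\qquad x\in X,\ g\in G .$$
They form an $r$-partite $r$-uniform hypergraph, and each $M_x=\{f(x,g)\mid g\in G\}$ is a perfect matching of size $d$. If $x\ne x'$ and $g,g'\in G$, then $L_j(x-x')=g'-g$ for some $j$. So $f(x,g)$ and $f(x',g')$ share the vertex $(j,g+L_jx)$, and the matchings $M_x$ are pairwise cross-intersecting.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ab} R. Aharoni and E. Berger, Rainbow matchings in $r$-partite $r$-graphs, {\em Electron. J. Combin.} 16 (2009), R119.

\bibitem{abcz} R. Aharoni, E. Berger, M. Chudnovsky and S. Zerbib, Rainbow paths and large rainbow matchings, {\em Electron. J. Combin.} 29 (2022), P1.10.

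\bibitem{ach} R. Aharoni, P. Charbit and D. Howard, On a generalization of the Ryser--Brualdi--Stein conjecture, {\em J. Graph Theory} 78 (2015), 143--156.

\bibitem{ayz} N. Alon, R. Yuster and U. Zwick, Color-coding, {\em J. ACM} 42 (1995), 844--856.

\bibitem{bhp} R. C. Baker, G. Harman and J. Pintz, The difference between consecutive primes, II, {\em Proc. London Math. Soc.} 83 (2001), 532--562.

\bibitem{bgs} J. Bar\'at, A. Gy\'arf\'as and G. N. S\'ark\"ozy, Rainbow matchings in bipartite multigraphs, arXiv:1505.01779.

\bibitem{bfky} C. Bowtell, A. Freschi, G. Kronenberg and J. Yan, A note on improved bounds for hypergraph rainbow matching problems, arXiv:2501.03216.

\bibitem{colbourn} C. J. Colbourn, Combinatorial aspects of covering arrays, {\em Le Matematiche} 59 (2004).

\bibitem{hss} E. Hazan, S. Safra and O. Schwartz, On the complexity of approximating $k$-set packing, {\em Comput. Complexity} 15 (2006), 20--39.

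\bibitem{klsst} J. Kulkarni, Y. P. Liu, A. Sah, M. Sawhney and J. Tarnawski, Online edge coloring via tree recurrences and correlation decay, {\em Proc. STOC} (2022).

\bibitem{lm} E. Lee and P. Manurangsi, Hardness of approximating bounded-degree Max 2-CSP and independent set on $k$-claw-free graphs, {\em Proc. ITCS} (2024).

\bibitem{lst} E. Lee, O. Svensson and T. Thiery, Asymptotically optimal hardness for $k$-set packing and $k$-matroid intersection, {\em Proc. STOC} (2025).

\bibitem{cps} D. Munh\'a Correia, A. Pokrovskiy and B. Sudakov, Short proofs of rainbow matching results, arXiv:2108.07734.

\bibitem{psz} C. Pohoata, L. Sauermann and D. Zakharov, Sharp bounds for rainbow matchings in hypergraphs, arXiv:2212.07580.

\bibitem{rodl} V. R\"odl, On a packing and covering problem, {\em European J. Combin.} 6 (1985), 69--78.

\end{thebibliography}

\end{document}
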